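\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{mytheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{hypothesis}{Hypothesis}

\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\O{{\mathcal O}}
\def\R{{\mathcal R}}
\def\N{{\mathcal N}}
\def\G{{\mathcal G}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\coh}{H}

\begin{document}
\title[Tamagawa's conjecture for hyperelliptic curves]{Tamagawa's conjecture for projective curves of genus two and for hyperelliptic curves}
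\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective curve of genus at least two over $\bar\F_p$. Tamagawa's conjecture predicts that the \'etale fundamental group of $X$, with no Galois action, determines $X$ as a scheme. We prove this when some \'etale cover of $X$ has a supersingular abelian surface in its Jacobian. For such $X$ we show that every isomorphism of fundamental groups comes from a unique isomorphism of schemes, and that the group distinguishes $X$ among projective curves over all algebraically closed fields. The main tool is a family of Zariski closed `slices' of the supersingular part of the Jacobian, which can be read off from the group. Finally, we verify the hypothesis for every curve of genus two and, for odd $p$, for every hyperelliptic curve.
\end{abstract}
\maketitle

\section{Introduction}\label{s:int}

Anabelian geometry rests on the expectation that a hyperbolic curve can be recovered from its fundamental group. In characteristic zero the geometric fundamental group of a projective curve knows only the genus, and the moduli are carried by a Galois action. In characteristic $p$ the geometric group itself varies with the curve, and Tamagawa conjectured that no Galois action is needed \cite{tam02}.

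Over $\bar\F_p$, the conjecture was proved for affine curves of genus zero by Tamagawa \cite{tam99,tam03}, and Sarashina \cite{sar} treated once-punctured elliptic curves for odd $p$. These proofs make essential use of the cusps. For projective curves, the best result in the literature is a finiteness theorem: only finitely many curves over $\bar\F_p$ have a given fundamental group. It is due to Raynaud \cite{ray02} and Pop--Sa\"\i di \cite{ps} in special cases, and to Tamagawa \cite{tam04} in general.

The aim of this article is to replace finiteness by uniqueness for a class of projective curves which contains all curves of genus two.

\subsection{The conjecture}\label{su:conj}
Put $k:=\bar\F_p$. A \emph{curve} is smooth, projective and connected, and $\Pi_X$ denotes the \'etale fundamental group of $X$. For curves $X,Y$ of genus at least two over $k$, let $\Isom(X,Y)$ be the set of isomorphisms of schemes, not necessarily $k$-linear. There is a natural map
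\begin{equation}\label{e:map}
\Isom(X,Y)\longrightarrow \Isom(\Pi_X,\Pi_Y)/\Inn(\Pi_Y).
\end{equation}
The conjecture asserts that the source is non-empty whenever the target is. In its general form it also allows other algebraically closed base fields.

\subsection{The hypothesis and the main theorems}\label{su:main}
We work under the following condition on $X$.

\begin{hypothesis}[Supersingularity hypothesis]
The Jacobian of some connected finite \'etale cover of $X$ contains a supersingular abelian surface.
\end{hypothesis}

\begin{mytheorem}\label{t:isom}
Let $X,Y$ be curves of genus at least two over $k$. If $X$ satisfies the Hypothesis, then \eqref{e:map} is bijective. In particular $\Out(\Pi_X)=\Aut(X)$ is an extension of an open subgroup of $\Gal(k/\F_p)$ by the finite group $\Aut_k(X)$.
\end{mytheorem}

Theorem \ref{t:isom} will be proved in \S\ref{su:pfisom}. Our second theorem removes the restriction on the base field of $Y$.

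\begin{mytheorem}\label{t:field}
Let $X$ be as in Theorem \ref{t:isom}, and let $Y$ be a curve over an arbitrary algebraically closed field $\Omega$. Then $\Pi_X\simeq\Pi_Y$ if and only if $Y\simeq X\otimes_k\Omega$ for some embedding $k\hookrightarrow\Omega$.
\end{mytheorem}

Theorem \ref{t:field} will be proved in \S\ref{su:pffield}. The Hypothesis is clear for supersingular curves, and the Appendix supplies the following further cases.

\begin{mytheorem}\label{t:examples}
The Hypothesis holds for every curve of genus two over $k$ and, if $p$ is odd, for every hyperelliptic or bielliptic curve of genus at least two. It also holds for every curve which dominates one of these.
\end{mytheorem}

Thus the conjecture holds for all projective curves of genus two over $\bar\F_p$, for every $p$.

\begin{remark}
We do not prove the conjecture for all projective curves. The Hypothesis would always hold if every curve of genus at least two over $k$ had an \'etale cover dominating any given curve. This is the circle of questions studied by Bogomolov and Tschinkel \cite{bt}, and we do not know the answer.
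\end{remark}

\subsection{The method}\label{su:method}
The group $\Pi_X$ determines the prime-to-$p$ torsion of the Jacobian $J$. By Raynaud's theory \cite{ray82}, it also determines which torsion points lie on a theta divisor \emph{after multiplication by some power of $p$}. This ambiguity is the main obstacle, because the resulting set is not closed. On the supersingular part $B\subset J$, however, a power of $p$ is a Frobenius endomorphism. The set therefore meets every prime-to-$p$ translate of $B$ in a closed subset, which we call a slice.

We use one slice to show that an isomorphism of fundamental groups is algebraic on $B$. This step adapts Zilber's model-theoretic argument \cite{zil}, which answered a question of Bogomolov, Korotiaev and Tschinkel, in the form developed by Castle and Hasson \cite{ch}. It relies on the trichotomy theorem of Castle, Hasson and Ye \cite{chy}. We then compare the slices at all other points, and an argument of Boxall \cite{box} extends the conclusion from $B$ to $J$. Little is known about the components of Raynaud's own divisor, so we use general theta divisors of high rank instead.

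\subsection{Notations}\label{su:not}
For an abelian variety $A$ over $k$, let $A^\flat\subset A(k)$ be the prime-to-$p$ torsion, and let $T_\ell A$, $V_\ell A$ be the Tate modules. The letter $\ell$ denotes a prime different from $p$. We write $\Fr^e:A\to A^{(p^e)}$ for the relative Frobenius and $\equiv$ for numerical equivalence. Closed subsets are identified with their sets of $k$-points.

For a curve $X$ of genus $g\geq2$, let $(J_X,\theta_X)$ be its principally polarized Jacobian, $L_x$ the line bundle of a point $x\in J_X(k)$, and $B_X\subset J_X$ the largest supersingular abelian subvariety. Note that $B_X(k)=B_X^\flat$. We drop the subscript $X$ when there is only one curve.

\subsection*{Organization of the article}
In \S\ref{s:slices} we define the slices and construct representations whose theta divisors are general. In \S\ref{s:ss} we recover the supersingular part of the Jacobian, and in \S\ref{s:jac} the polarized Jacobian. Theorems \ref{t:isom} and \ref{t:field} are deduced in \S\ref{s:proofs}. Appendix \ref{s:app} proves Theorem \ref{t:examples}.

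\section{Theta divisors and their slices}\label{s:slices}

\subsection{The non-ordinary locus}\label{su:locus}
Let $F$ be the absolute Frobenius of $X$ and put $\R:=F_*\O_X/\O_X$. This bundle has rank $p-1$ and Euler characteristic $0$, and it is stable \cite{jos}. For a bundle $V$ of rank $n$ and degree $0$, the determinantal locus
\[
\Theta(V):=\{x\in J\mid \coh^0(X,\R\otimes V\otimes L_x)\neq0\}
\]
is either $J$ or an effective divisor $\equiv n(p-1)\theta$. Raynaud proved that $\Theta(\O_X)\neq J$ \cite{ray82}.

A continuous representation $\rho:\Pi_X\to\GL_n(k)$, with $k$ discrete, defines a bundle $V_\rho$ of degree $0$. We have $(F^i)^*V_\rho=V_{\rho_i}$, where $\rho_i$ is obtained by raising the matrix entries to the power $p^i$. Put $\Theta_{\rho,i}:=\Theta(V_{\rho_i})$. In rank one this construction identifies $\Hom(\Pi_X,k^\times)$ with $J^\flat$, and we write $\chi_x$ for the character of $x$. For irreducible $\rho$ of dimension $n\geq2$, define
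\[
\N_\rho:=\{x\in J^\flat\mid \dim_k\coh^1(\Pi_X,\rho\otimes\chi_x)<n(g-1)\}.
\]

An isomorphism $\sigma:\Pi_X\to\Pi_Y$ induces an isomorphism $\sigma_*:J_X^\flat\to J_Y^\flat$ which carries $\N_\rho$ onto $\N_{\rho\sigma^{-1}}$. The curves are $K(\pi,1)$ spaces and the Weil pairing is a cup product, so $\sigma_*$ preserves the Weil pairing on $T_\ell$ up to a scalar.

The next lemma is the standard link with theta divisors (cf.\ \cite{ray82,tam03}).

\begin{lemma}\label{l:crit}
A point $x\in J^\flat$ lies in $\N_\rho$ if and only if $p^ix\in\Theta_{\rho,i}$ for some $i\geq0$.
\end{lemma}

\begin{proof}
Put $V_i:=V_{\rho_i}\otimes L_x^{p^i}$. This is a periodic sequence of bundles with $\coh^0(V_i)=0$ and $\dim\coh^1(V_i)=n(g-1)$. By the Artin--Schreier sequence, $\dim\coh^1(\Pi_X,\rho\otimes\chi_x)$ is the stable rank of the composites of the maps $F:\coh^1(V_i)\to\coh^1(V_{i+1})$. It equals $n(g-1)$ exactly when all these maps are injective. The kernel of the $i$-th map is $\coh^0(\R\otimes V_i)$.
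\end{proof}

Choose $q=p^{2r}$ with the following properties, which hold for all sufficiently divisible $r$. We require that $\rho_r=\rho$, and that $X$, its $k$-automorphisms and all $\Theta_{\rho,i}$ are defined over $\F_q$. We also require that the $q$-Frobenius $\pi$ of $J$ acts on $B$ as $p^r$, and that no quotient of two distinct eigenvalues of $\pi$ is a root of unity. Put
\[
u:=p^r\pi^{-1}\in\Aut(J^\flat),\qquad Z_\rho:=\bigcup_{0\leq i<r}[p^i]^{-1}\Theta_{\rho,i}.
\]
The automorphism $u$ fixes $B$ pointwise and preserves the Weil pairing. For a closed subset $Z\subset J$ and $x\in J(k)$, define the \emph{slice}
\[
Z[x]:=\{h\in B\mid x+h\in Z\}.
\]
As $\pi$ preserves $Z_\rho$, Lemma \ref{l:crit} shows that $\N_\rho=\bigcup_ju^j(Z_\rho\cap J^\flat)$, and that $\pi$ preserves $\N_\rho$. Hence
\begin{equation}\label{e:slice}
(\N_\rho-x)\cap B=\bigcup_{j\in\Z}Z_\rho[u^jx],\qquad x\in J^\flat.
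\end{equation}
The orbit of $x$ under $u$ is finite, so this set is closed.

\subsection{General bundles}\label{su:general}
Call a closed subset of an abelian variety \emph{thin} if it contains no sum $A_1+A_2$ of two infinite sets. Taking irreducible components of the closures of $A_1,A_2$, one sees that a finite union of thin sets is thin. So is the preimage of a thin set under an isogeny. A thin set contains no translate of a non-zero abelian subvariety. In particular, in dimension at least two every thin prime divisor has finite stabilizer, and is therefore ample.

Call a bundle $V$ of degree $0$ \emph{general} if $\Theta(V)$ is thin and $\Theta(V)=dD$ for a prime divisor $D$ and some $d\mid p-1$.

\begin{proposition}\label{p:general}
For large $n$, the general bundles contain a dense open subset of the moduli space of stable bundles of rank $n$ and degree $0$.
\end{proposition}

\begin{proof}
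Put $m:=(2g+1)^2$ and $\nu:=m(p-1)$, and let $n>4\nu^2+mg$. Let $Q$ be the usual smooth irreducible open subscheme of a Quot scheme which parametrizes the semistable bundles $U$ of rank $n$ and degree $0$, together with a basis of sections of a fixed high twist. We take $V=U^\vee$.

Let $(W_s)_{s\in S}$ be a family of bundles of rank less than $n$, with $S$ irreducible. The scheme of triples $(U,s,U\twoheadrightarrow W_s)$ is then empty, or irreducible of dimension
\begin{equation}\label{e:dim}
\dim Q+\dim S+n\chi(W_s).
\end{equation}
Indeed, up to the choice of basis it is open in the stack of extensions $0\to K\to U\to W_s\to0$. That is a vector bundle stack over the product of $S$ with the smooth irreducible stack of bundles $K$. Its dimension over $S$ is $-\chi(K,K)-\chi(W_s,K)=-\chi(U,U)+\chi(U,W_s)$.

\emph{Images of maps.} For $j\leq m$ and $x\in J^j$, put $W_x:=\bigoplus_i\R\otimes L_{x_i}$. This bundle is polystable, with $\chi=0$ and rank at most $\nu$. Let $W'\subset W_x$ be a subsheaf with $\chi(W')=-\delta<0$. Every quotient bundle of $W'$ has slope at least $g-1-\delta$. The torsion of $W_x/W'$ has length at most $\delta$, and every subsheaf of its torsion-free quotient has slope at most $g-1+\delta$. Twisting down by an effective divisor of degree $2\delta+1$, we obtain
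\[
\dim\Hom(W',W_x/W')\leq\nu\delta+\nu^2(2\delta+1)\leq4\nu^2\delta.
\]
So the pairs $(x,W')$ form a family of dimension at most $mg+4\nu^2\delta<n\delta$. Quotients of $U$ have non-negative degree, so only finitely many $\delta$ can occur for them. By \eqref{e:dim}, there is a dense open $Q^\circ\subset Q$ on which the image of every map $U\to W_x$ has $\chi=0$.

Call $x$ \emph{separated} if $x_i-x_{i'}\notin J[p-1]$ for $i\neq i'$. The stable summands of $W_x$ then have distinct determinants. Hence, for $U\in Q^\circ$, a map $U\to W_x$ whose components are all non-zero is surjective. For an irreducible locally closed set $S\subset J^j$ of separated tuples, put
\[
I_S:=\{(U,x)\in Q^\circ\times S\mid x_i\in\Theta(U^\vee)\text{ for all }i\}.
\]
This is the image of a scheme of triples as above, and $\mathbb G_m^j$ acts freely on the fibres. Therefore $I_S$ is empty or irreducible, and $\dim I_S\leq\dim Q+\dim S-j$.

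\emph{Thinness.} Put $a:=2g+1$, and let $S\subset J^{a^2}$ consist of the separated tuples of the form $(y_i+z_{i'})_{1\leq i,i'\leq a}$. Then $\dim S\leq2ag<a^2$, so $I_S$ does not dominate $Q$. Every sum of two infinite sets contains such a tuple. Hence $\Theta(U^\vee)$ is thin for $U$ in a dense open set.

\emph{Irreducibility.} Let $\Theta_\eta$ be the theta divisor at the generic point $\eta$ of $Q$, and let $S$ be the set of separated pairs. The generic fibre of $I_S$ is irreducible. It is dense in $\Theta_\eta\times_\eta\Theta_\eta$, since its complement has dimension at most $g-1<2g-2$. Thus $\Theta_\eta$ is geometrically irreducible, say $\Theta_{\bar\eta}=dD$ with $D$ prime. The same then holds, with the same $d$, on a dense open subset of $Q$.

Finally, specialize $V$ to a sum of sufficiently general line bundles of degree $0$. Then $\Theta(V)$ becomes a sum of translates of $\Theta(\O_X)$ without common components, so $d$ divides the divisor $\Theta(\O_X)\equiv(p-1)\theta$. Taking Euler characteristics gives $d^g\mid(p-1)^g$.
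\end{proof}

\subsection{General representations}\label{su:reps}
Call an irreducible representation $\rho$ \emph{general} if its dimension is at least two and prime to $p$, and all the bundles $V_{\rho_i}$ are general. For such $\rho$ the set $Z_\rho$ is thin. Hence, if $B\neq0$, all its slices are non-empty divisors of $B$.

Ducrohet and Mehta \cite{dm} used Hrushovski's theorem to show that Frobenius-periodic bundles are dense. The same argument controls a whole Frobenius orbit.

\begin{lemma}\label{l:rep}
General representations of $\Pi_X$ exist.
\end{lemma}

\begin{proof}
Take $n$ large and prime to $p$, and let $M$ be the moduli space in Proposition \ref{p:general}. Choose a model of $X$ over $\F_{p^a}$. Write $F^a=\phi\circ\gamma$, where $\phi$ is the $k$-linear Frobenius endomorphism and $\gamma$ is the automorphism of $X$ induced by the Frobenius of $k/\F_{p^a}$.

Pull-back by the relative Frobenius is a dominant rational map between the moduli spaces of bundles with trivial determinant \cite[Theorem A.6]{oss}, and it is surjective on Jacobians. Hence $\phi^*$ is a dominant rational self-map of $M$. For the same reason there is a dense open $M^\circ\subset M$ on which $(F^i)^*V$ is stable and general for $0\leq i\leq a$.

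Hrushovski's theorem \cite[Theorem 0.1]{var} says that an irreducible correspondence on an irreducible variety over a finite field, with both projections dominant, meets the graph of every large power of Frobenius. So there are $V\in M^\circ(k)$ and $m$ with $(F^a)^*V\simeq(\gamma^m)^*V$. Every Frobenius pull-back of $V$ is then a Galois conjugate of some $(F^i)^*V$ with $i<a$, and so is general. Since $V$ has finitely many Galois conjugates, it is Frobenius-periodic. By \cite{ls} it is of the form $V_\rho$, and $\rho$ is irreducible because $V$ is stable.
\end{proof}

\section{The supersingular part}\label{s:ss}

\subsection{Preliminary}\label{su:prelim}

\begin{lemma}\label{l:comp}
Let $\alpha:A'\to A$ be an \'etale isogeny in dimension $b\geq2$, and let $D\subset A$ be an ample prime divisor. If $\alpha^{-1}D$ has $w$ irreducible components, then $w$ divides both $\deg\alpha$ and $\chi(\O_A(D))$.
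\end{lemma}

\begin{proof}
The kernel of $\alpha$ permutes the components transitively, so $w\mid\deg\alpha$. After dividing by the stabilizer of a component $D'$, we may assume that $\deg\alpha=w$. Then $\alpha^*D\equiv wD'$, so $w\chi(\O(D))=w^b\chi(\O(D'))$.
\end{proof}

The next statement is a variant of the reconstruction theorems of \cite{zil,ch}, in which the distinguished subset may be reducible. For $c\in\hat\Z$, the power $p^c$ acts on every $A^\flat$.

\begin{proposition}\label{p:zilber}
Let $B_1,B_2$ be supersingular abelian varieties of dimension at least two, and let $s:B_1(k)\to B_2(k)$ be an isomorphism of groups. Suppose that $s(Z)$ is closed for some non-empty thin divisor $Z\subset B_1$. Then, for some $c\in\hat\Z$, the map $p^{-c}s$ is induced by a purely inseparable isogeny.
\end{proposition}

\begin{proof}
The structure $\mathcal M:=(B_1(k),+,Z)$ is interpretable in $k$, so it has finite Morley rank. Choose a strongly minimal definable subset $E\subset B_1(k)$. By Zilber's indecomposability theorem, there is an infinite connected definable subgroup $A$ contained in a finite sum of translates of $\pm E$. It is an abelian subvariety.

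We claim that $x\mapsto(Z-x)\cap A$ has finite fibres. Otherwise it takes a constant value $S$ on a dense open subset $C^\circ$ of a complete irreducible curve $C\subset B_1$. We have $S\neq A$, as $Z$ is thin. For $a\in A\setminus S$, the curve $C+a$ meets the ample divisor $Z$, whereas $C^\circ+a$ does not. So $A\setminus S$ is covered by the finitely many sets $Z-y$ with $y\in C\setminus C^\circ$. One of them must contain $A$, which contradicts thinness.

The claim also holds over algebraically closed extensions of $k$. By stability, definable subsets of $A$ are definable with parameters in $A$. Hence $\mathcal M$ is almost internal to $A$, and so to $E$. If $E$ were locally modular, then $\mathcal M$ would be one-based and $Z$ would be a Boolean combination of cosets \cite{hp}. This too contradicts thinness.

We now use the following consequence \cite[\S2]{ch} of the restricted trichotomy theorem \cite{chy}. An expansion of a divisible abelian group which is interpretable in an algebraically closed field, and almost internal to a non-locally modular strongly minimal set, interprets an infinite field and admits an interpretable injection into a power of that field. Transport this field and this injection by $s$ to the structure $(B_2(k),+,s(Z))$, which is also interpretable in $k$. Both fields are constructibly isomorphic to $k$ \cite[Theorem 4.15]{poi}. We obtain $\tau\in\Aut(k)$ and constructible injections $f_i:B_i(k)\to k^N$ with $f_2\circ s=\tau\circ f_1$. Thus $s\circ\tau^{-1}:B_1^\tau(k)\to B_2(k)$ has constructible graph. This graph is an algebraic subgroup, so it defines a quasi-isogeny.

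Finally, $B_1$ is isogenous to a power of an elliptic curve over $\F_p$ whose Frobenius $\varpi$ satisfies $\varpi^2=-p$. On the Tate modules of that curve, $\tau$ acts as $\pm p^c$ or $\pm p^c\varpi$ for some $c\in\hat\Z$. Hence $p^{-c}s$ is induced on all $V_\ell$ by one quasi-isogeny, which is bijective on all $T_\ell$. After changing $c$ by an integer, it is an isogeny of $p$-power degree. It is purely inseparable because $B_1(k)$ has no $p$-torsion.
\end{proof}

\subsection{The recovery of $B$}\label{su:B}
Assume that $b:=\dim B_X\geq2$, and fix a general representation $\rho$ of $\Pi_X$. Let $\G$ be the stabilizer of $\N_\rho$ in $\Aut(J_X^\flat)=\prod_\ell\GL(T_\ell J_X)$. It is a closed subgroup.

\begin{lemma}\label{l:oneprime}
If $\gamma\in\G$ acts trivially on $T_{\ell'}J_X$ for all $\ell'\neq\ell$, then it acts trivially on $T_\ell B_X$.
\end{lemma}

\begin{proof}
Let $Z$ be an irreducible component of $Z_\rho[0]$. It is an ample divisor of $B$. Write $h_\ell$ for the $\ell$-primary part of a point $h$. Call $a\in B[\ell^\infty]$ \emph{frequent} if $Z_a:=\{h\in Z\mid h_\ell=a\}$ is dense in $Z$.

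We first count frequent points, in the manner of \cite{poo}. Choose $n_0$ such that $Z$ and $B[\ell]$ are rational over $\F_{q^{n_0}}$, and let $N$ be the largest power of $\ell$ dividing $p^{rn_0}-1$. We can make $N$ arbitrarily large. Let $n=n_0n'$, where $n'\to\infty$ is prime to $\ell$. Then $B(\F_{q^n})=B[p^{rn}-1]=B[N]\oplus NB(\F_{q^n})$.

For $a\in B[N]$, the rational points of $[N]^{-1}(Z-a)$ map $N^{2b}$-to-one onto those of $Z_a$. By Lemma \ref{l:comp}, $[N]^{-1}(Z-a)$ has at most $\kappa:=\chi(\O_B(Z))$ geometric components. The Lang--Weil estimate shows that $Z_a$ has at most $(\kappa+o(1))N^{-2b}q^{n(b-1)}$ rational points. If $a$ is not frequent, it has only $O(q^{n(b-2)})$. Since $|Z(\F_{q^n})|\sim q^{n(b-1)}$, at least $|B[N]|/\kappa$ elements of $B[N]$ are frequent.

Let $a$ be frequent and put $t:=(\gamma-1)a$. For $h\in Z_a$ we have $h+t=\gamma h\in\N_\rho$. The set $(\N_\rho-t)\cap B$ is closed by \eqref{e:slice}, so it contains $Z$. Therefore $u^jt+Z\subset Z_\rho$ for some $j$. As $Z_\rho$ is thin, only finitely many $x$ satisfy $x+Z\subset Z_\rho$. So $t$ lies in a finite set independent of $a$ and $N$. It follows that $(\gamma-1)B[N]$ has bounded order. The divisible group $(\gamma-1)B[\ell^\infty]$ is thus finite, hence zero.
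\end{proof}

\begin{proposition}\label{p:B}
Let $\sigma:\Pi_X\to\Pi_Y$ be an isomorphism, and suppose that $\dim B_X\geq2$. Then $\sigma_*B_X=B_Y$. For some $c\in\hat\Z$, the restriction of $p^{-c}\sigma_*$ to $B_X$ is a purely inseparable isogeny $B_X\to B_Y$.
\end{proposition}

\begin{proof}
Choose one $q$ as in \S\ref{su:locus} for both $\rho$ and $\rho\sigma^{-1}$, and identify $J_Y^\flat$ with $J_X^\flat$ by $\sigma_*$. Then both $\pi_X$ and $\pi_Y$ belong to $\G$.

Fix $\ell$, and let $\mathcal P$ be a Sylow pro-$\ell$ subgroup of $\G$. Its image in $\GL(T_\ell J_X)$ is open in the image of $\G$. So there are $x,y\in\mathcal P$ which act on $T_\ell J_X$ as $\pi_X^a$ and $\pi_Y^a$, for some $a\geq1$. For $\ell'\neq\ell$, the image of $\mathcal P$ in $\GL(T_{\ell'}J_X)$ is a finite $\ell$-group, hence is monomial over $\bar\Q_{\ell'}$. Therefore $x^{(2g)!}$ and $y^{(2g)!}$ commute on $T_{\ell'}J_X$.

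By Lemma \ref{l:oneprime}, their commutator fixes $V_\ell B_X$. With $a':=a(2g)!$, this gives
\[
\pi_X^{a'}\pi_Y^{a'}v=\pi_Y^{a'}\pi_X^{a'}v=p^{ra'}\pi_Y^{a'}v,\qquad v\in V_\ell B_X.
\]
The $p^{ra'}$-eigenspace of $\pi_X^{a'}$ is exactly $V_\ell B_X$, so $\pi_Y^{a'}$ preserves this space. By the choice of $q$, the semisimple operator $\pi_Y$ is a polynomial in $\pi_Y^{a'}$, and so preserves it too. As $\ell$ was arbitrary, $\pi_Y$ preserves $B_X(k)$.

Let $\G'$ be the stabilizer of $B_X(k)$ in $\G$. It preserves the thin divisor $\N_\rho\cap B_X=Z_\rho[0]$. By Proposition \ref{p:zilber}, its image in $\mathrm{PGL}(V_\ell B_X)$ is countable. Being compact, this image is finite. So some power $\pi_Y^m$ is a scalar $\lambda$ on $V_\ell B_X$. The Weil pairing is non-zero on this space, whence $\lambda^2=q^m$. Thus $V_\ell B_X\subset V_\ell B_Y$ for all $\ell$, that is, $\sigma_*B_X\subset B_Y$.

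In particular $\dim B_Y\geq2$, and equality follows by symmetry. Now $\sigma_*$ maps $\N_\rho\cap B_X$ onto the closed set $\N_{\rho\sigma^{-1}}\cap B_Y$, and Proposition \ref{p:zilber} gives the last assertion.
\end{proof}

\section{The polarized Jacobian}\label{s:jac}

\subsection{Three lemmas}\label{su:lemmas}
The first lemma goes back to Boxall \cite{box}. We include the proof. For a finite set $\Sigma$ of primes different from $p$, let $A[\Sigma^\infty]$ denote the $\Sigma$-primary torsion.

\begin{lemma}\label{l:boxall}
The closure of any subset of $A[\Sigma^\infty]$ is a finite union of translates of abelian subvarieties of $A$.
\end{lemma}

\begin{proof}
We may assume that the closure $W$ is irreducible. Dividing by its stabilizer, we may assume that $W+t\neq W$ for $t\neq0$, and we must show that $W$ is a point. Put $M:=\prod_{\ell\in\Sigma}\ell^2$, and choose a finite field $k_0$ over which $W$ and $A[M]$ are rational.

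Let $x\in W\cap A[\Sigma^\infty]$ have a component $x_\ell$ which is not rational over $k_0$. The pro-$\ell$ factor of $\Gal(k/k_0)$ moves only this component. It contains an element $\gamma$ with $\gamma x\neq x$ and $\gamma^\ell x=x$. The point $t:=\gamma x-x$ is killed by $1+\gamma+\dots+\gamma^{\ell-1}$. This operator is $\ell$ times a unit on $T_\ell A$, since $\gamma\equiv1\pmod{\ell^2}$. Hence $0\neq t\in A[M]$ and $x\in W\cap(W-t)$. So the dense set $W\cap A[\Sigma^\infty]$ lies in the union of a finite set and finitely many proper closed subsets of $W$. Thus $W$ is a point.
\end{proof}

\begin{lemma}\label{l:orbit}
Let $T$ be a $\Z_\ell$-lattice and let $u\in\GL(T)$ be semisimple, with $u^a-1$ of rank at least three for all $a\geq1$. Let $\mathcal U$ be the closure of $u^\Z$. If $w\in\End(T\otimes\Q)$ satisfies $wv\in\mathcal Uv$ for all $v$ in a non-empty open subset of $T$, then $w\in\mathcal U$.
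\end{lemma}

\begin{proof}
The group $\mathcal U$ has an open subgroup $\exp(\Z_\ell\Lambda)$, with $\Lambda$ semisimple, of rank at least three and divisible by $\ell^2$. After multiplying $w$ by an element of $\mathcal U$ and shrinking the open set, we have $wv=\exp(t(v)\Lambda)v$ with $t(v)\in\Z_\ell$.

Let $\xi$ be a linear form over $\bar\Q_\ell$ with $\xi\circ\Lambda=\lambda\xi$ and $\lambda\neq0$. Shrinking again, we may assume that $\xi(v)\neq0$. Then $t(v)=\lambda^{-1}\log(\xi(wv)/\xi(v))$ is analytic. Differentiating in $v$ shows that $w-\exp(t(v)\Lambda)$ has rank at most one. For $t\neq t'$, however, $\exp(t\Lambda)-\exp(t'\Lambda)$ has the same rank as $\Lambda$. So $t$ is constant.
\end{proof}

The third lemma controls the $p$-part of a quasi-isogeny.

\begin{lemma}\label{l:ppart}
Let $(J_i,\theta_i)$, $i=1,2$, be principally polarized abelian varieties of dimension $g\geq2$. Let $A\subset J_1\times J_2$ be an abelian subvariety whose projections $\alpha,\beta$ are isogenies of $p$-power degree, with $\beta^*\theta_2$ proportional to $\alpha^*\theta_1$. Let $D_0\subset A$ be a prime divisor, with reduced images $D_i\subset J_i$. Suppose that, for some integer $m$ prime to $p$,
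\[
D_1\equiv m\theta_1,\qquad D_2\cdot\theta_2^{g-1}<pm\,\theta_2^g.
\]
Then $\Fr^{e'}\circ\beta\alpha^{-1}=\iota\circ\Fr^e$ for some $e,e'\geq0$ and some isomorphism $\iota:J_1^{(p^e)}\to J_2^{(p^{e'})}$ of principally polarized abelian varieties.
\end{lemma}

\begin{proof}
Replace $\beta$ by $\Fr^{e'}\circ\beta$ for large $e'$, and $A$ by $A/(\ker\alpha)^0$. We may then assume that $\alpha$ is \'etale, and $(\alpha,\beta)$ is still injective on points. Since $\chi(\O(D_1))=m^g$ is prime to $p$, Lemma \ref{l:comp} gives $D_0=\alpha^*D_1$. Comparing degrees, $\beta^*\theta_2\equiv p^e\alpha^*\theta_1$ for some integer $e$, and $\deg\beta=p^{eg}\deg\alpha$.

The scheme-theoretic stabilizer of $D_1$ lies in $J_1[m]$, which is \'etale of order prime to $p$. Hence the translates of $D_0$ by the points of $\ker\beta$ are distinct. Let $p^t$ be their number, and put $H:=(\ker\beta)^0$.

The pull-back to $A$ of the prime divisor defined by $D_0$ in $A/H$ is $p^fD_0$ for some $f\geq0$, because $A\to A/H$ is a factor of a power of $\Fr$. So $\alpha(H)\simeq H$ stabilizes the subscheme $p^fD_1=(\Fr^f)^*D_1^{(p^f)}$. Therefore $\Fr^f(\alpha(H))$ stabilizes $D_1^{(p^f)}$, and is trivial. Thus $H\subset\ker\Fr^f$.

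Now $\beta^*D_2\equiv p^{t+f}D_0$, so $D_2\equiv p^{t+f-e}m\theta_2$. The assumed inequality forces $t+f\leq e$. Consequently
\[
p^{eg}\deg\alpha=\deg\beta\leq p^{t+fg}\leq p^{(t+f)g}\leq p^{eg}.
\]
Equality holds throughout. As $g\geq2$, we get $\deg\alpha=1$, $t=0$ and $\ker\beta=\ker\Fr^e$. The resulting isomorphism $\iota$ respects the polarizations, since $(\Fr^e)^*\theta_1^{(p^e)}\equiv p^e\theta_1$.
\end{proof}

\subsection{The comparison of slices}\label{su:compare}

\begin{proposition}\label{p:jac}
Let $\sigma:\Pi_X\to\Pi_Y$ be an isomorphism. Suppose that $B_X$ and $J_X/B_X$ both have dimension at least two. Then there are $e,e'\geq0$ and an isomorphism $\iota:J_X^{(p^e)}\to J_Y^{(p^{e'})}$ of principally polarized abelian varieties with the following property. Any elements of $\Aut_k(X)$ and $\Aut_k(Y)$ which are intertwined by $\sigma_*$ are also intertwined by $\iota$.
\end{proposition}

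\begin{proof}
Let $\rho$ be a general representation of $\Pi_X$, of dimension $n$. Write $\Theta_{\rho,0}=dD$ with $D$ prime and $d\mid p-1$. By Proposition \ref{p:B}, some $s:=p^{-c}\sigma_*$ restricts to a purely inseparable isogeny $\psi_0:B_X\to B_Y$. Put $b:=\dim B_X$.

Applying an automorphism of $k$ to the coefficients does not change the dimension of $\coh^1$. Hence $s\N_\rho=\N_{\rho'}$ for a Frobenius conjugate $\rho'$ of $\rho\sigma^{-1}$. Let $u$ and $Z':=Z_{\rho'}$ be the objects attached in \S\ref{su:locus} to $Y$ and $\rho'$.

\emph{Step 1: a correspondence.} Let $\Gamma\subset J_X\times J_Y$ be the locally closed set of pairs $(x,y)$ such that
\[
Z'[y]\neq B_Y\quad\text{and}\quad\dim\bigl(\psi_0(D[x])\cap Z'[y]\bigr)\geq b-1.
\]
A proper closed subset of $B_Y$ has finitely many components of dimension $b-1$. These are infinite and $D$ is thin, so $\Gamma\to J_Y$ has finite fibres. Thus $\dim\Gamma\leq g$.

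For $x\in J_X^\flat$, formula \eqref{e:slice} gives
\[
\psi_0(D[x])\subset\psi_0\bigl((\N_\rho-x)\cap B_X\bigr)=\bigcup_jZ'[u^jsx]\neq B_Y.
\]
In particular $Z'\neq J_Y$, and
\begin{equation}\label{e:graph}
\text{for every }x\in J_X^\flat\text{ there is }j\text{ with }(x,u^jsx)\in\Gamma.
\end{equation}

\emph{Step 2: linearity.} Fix a finite set $\Sigma$ of primes different from $p$. Consider the points in \eqref{e:graph} with $x\in J_X[\Sigma^\infty]$. By Lemma \ref{l:boxall}, their closure is a finite union of translates $C$ of abelian subvarieties.

If $C$ dominates $J_X$, then it has dimension $g$ and is an irreducible component of $\bar\Gamma$. It is then a translate of the graph of some $\psi_C\in\Hom(J_X,J_Y)\otimes\Q$. So $Ny=(N\psi_C)x$ for all $(x,y)\in C$, for a suitable integer $N\geq1$. If $C$ does not dominate $J_X$, its projection lies in a proper algebraic subgroup.

Let $v\in T_\Sigma:=\prod_{\ell\in\Sigma}T_\ell J_X$, and apply \eqref{e:graph} to the images of $v$ in $J_X[(\prod_{\ell\in\Sigma}\ell)^i]$ for $i\geq1$. One translate $C$ occurs for infinitely many $i$. If it does not dominate $J_X$, then $v$ lies in the Tate module of a proper abelian subvariety depending only on $C$. Otherwise, by compactness, $\psi_Cv\in u^{\hat\Z}sv$.

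This covers $T_\Sigma$ by finitely many closed sets, of which those of the first kind have empty interior. So there is a dominating $C$ such that $\psi_Cv\in u^{\hat\Z}sv$ on a non-empty open subset of $T_\Sigma$. On $T_\ell J_Y$, each $u^a-1$ has rank $2\dim(J_Y/B_Y)\geq4$. Lemma \ref{l:orbit} therefore gives
\begin{equation}\label{e:psi}
\psi_C\in u^{\hat\Z}s\quad\text{on }T_\ell J_X
\end{equation}
for all $\ell\in\Sigma$. Since $\bar\Gamma$ has finitely many components, one component $C$ satisfies \eqref{e:psi} for all $\ell\neq p$. Fix it, and put $\psi:=\psi_C$.

By \eqref{e:psi}, $\psi$ is bijective on every $T_\ell$ and preserves the Weil pairing up to a scalar. It also intertwines any automorphisms which $\sigma_*$ intertwines, because $u$ commutes with $\Aut_k(Y)$.

\emph{Step 3: the divisors.} The set $\Gamma$ is stable under the connected group $\Delta:=\{(h,\psi_0h)\mid h\in B_X\}$, and hence so is $C$. By the definition of $\Gamma$, every $\Delta$-orbit in the dense open subset $C\cap\Gamma$ of $C$ meets $D\times Z'$ in dimension at least $b-1$. Hence $C\cap(D\times Z')$ contains a prime divisor of $C$. This divisor projects onto $D$, and into $[p^i]^{-1}\Theta_{\rho',i}$ for some $i$.

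Apply $(1,p^i)$ and translate to the origin. We obtain a prime divisor $D_0$ on the graph $A\subset J_X\times J_Y$ of $p^i\psi$. Its first image is a translate of $D$, and its second image lies in a translate of $\Theta_{\rho',i}\equiv n(p-1)\theta_Y$. By Step 2, the projections of $A$ have $p$-power degree and the two polarizations are proportional on $A$.

Finally $D\equiv m\theta_X$, where $m:=n(p-1)/d$ is prime to $p$, and $n(p-1)<pm$. So Lemma \ref{l:ppart} applies to $p^i\psi$ and produces $\iota$. The intertwining property passes from $\psi$ to $\iota$, as Frobenius is functorial.
\end{proof}

\section{The proofs of the main theorems}\label{s:proofs}

\subsection{The proof of Theorem \ref{t:isom}}\label{su:pfisom}
For injectivity, let $f\in\Aut(X)$ induce the trivial outer automorphism. It acts trivially on $\coh^2(X,\Z_\ell)=\Z_\ell(-1)$ for every $\ell$. So it fixes all roots of unity, and is $k$-linear. It also acts trivially on $J^\flat$. Since $\Aut_k(X)$ acts faithfully on $J$, we get $f=1$.

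For surjectivity, let $\sigma:\Pi_X\to\Pi_Y$ be an isomorphism. Raynaud proved that a curve of genus at least two has, for all large primes $\ell$, an \'etale cyclic cover of degree $\ell$ whose Prym variety is ordinary \cite[\S4.3]{ray82}. Together with the Hypothesis, this shows that the Galois \'etale covers $X'\to X$ with
\[
\dim B_{X'}\geq2\quad\text{and}\quad\dim J_{X'}/B_{X'}\geq2
\]
are cofinal among all \'etale covers.

Let $X'$ be such a cover, with group $G$, and let $Y'\to Y$ correspond to it under $\sigma$. The induced map $J_{X'}^\flat\to J_{Y'}^\flat$ is $G$-equivariant. Proposition \ref{p:jac} thus gives a $G$-equivariant isomorphism $\iota$ between the polarized Jacobians of Frobenius twists of $X'$ and $Y'$. By Torelli's theorem, $\iota$ or $-\iota$ comes from an isomorphism of these twists. That isomorphism is $G$-equivariant, because automorphisms act faithfully on the Jacobian. A Frobenius twist of a curve is isomorphic to it as a scheme. So the set $\mathcal I(X')$ of $G$-equivariant isomorphisms of schemes $X'\to Y'$ is non-empty.

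The group $\Aut(X')$ contains $\Gal(k/\F_q)$ with finite index, for large $q$. It is therefore profinite for the topology of pointwise convergence on the function field. The set $\mathcal I(X')$ is closed in a torsor under this group, hence is compact. Equivariant isomorphisms descend to intermediate Galois covers, so these sets form an inverse system with continuous transition maps. Its limit is non-empty. An element of the limit is a $\sigma$-equivariant isomorphism of universal covers, and it descends to an isomorphism $X\to Y$ inducing $\sigma$. \qed

\subsection{The proof of Theorem \ref{t:field}}\label{su:pffield}
The fundamental group of a projective curve is invariant under extensions of algebraically closed fields, which gives one implication. Conversely, suppose that $\Pi_Y\simeq\Pi_X$. Comparing the ranks of the pro-$\ell$ abelianizations for all primes, including $p$, shows that $Y$ has the same genus as $X$ and that $\Omega$ has characteristic $p$. By Theorem \ref{t:isom}, it suffices to show that $Y$ is defined over $k$.

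Choose a model of $Y$ over a finitely generated extension $K$ of $k$. The absolute Galois group of $K$ acts trivially on $\coh^2(Y,\Z_\ell)$ for all $\ell$. By Theorem \ref{t:isom}, its image in $\Out(\Pi_Y)\simeq\Aut(X)$ lies in the finite group $\Aut_k(X)$. After enlarging $K$ we may assume that this image is trivial. Choose a $k$-embedding of $K$ in $\hat K:=k((t))$ for which $Y$ has a smooth projective model $\mathcal Y$ over $k[[t]]$.

The group $\Pi_Y$ has trivial centre, as a central element acts trivially on the Jacobian of every Galois cover. Hence $\pi_1(Y_{\hat K})$ is the direct product of $\Pi_Y$ and its centralizer. So every Galois \'etale cover $Y'\to Y$, with group $G$, is defined over $\hat K$ together with its $G$-action, and has trivial outer Galois action.

A curve of genus at least two has good reduction if inertia acts trivially, by outer automorphisms, on its pro-$\ell$ fundamental group \cite[Theorem 5.3]{tam97}. Thus $Y'$ has a smooth projective model $\mathcal Y'$. The group $G$ acts faithfully on its special fibre, and $\mathcal Y'/G=\mathcal Y$ by uniqueness of the smooth model. The Riemann--Hurwitz formula shows that the cover of special fibres is \'etale.

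The specialization map on $\Pi_Y$ is therefore an isomorphism. By Tamagawa's theorem \cite{tam04}, this is possible for a smooth family of hyperbolic curves over $k[[t]]$ only if the geometric generic fibre is defined over $k$. \qed

\appendix
\section{Curves Satisfying the Hypothesis}\label{s:app}

We prove Theorem \ref{t:examples}. If a curve satisfies the Hypothesis, then so does every curve dominating it, by pulling back the cover. By definition, a curve satisfies the Hypothesis if one of its \'etale covers does. Below, a fibre product of curves means a component of its normalization. The use of torsion points on an elliptic curve is due to Bogomolov and Tschinkel \cite{bt}.

\subsection{Odd characteristic}
Let $X$ be hyperelliptic, and let $E\to\PP^1$ be the double cover branched at four of its branch points. Then $X\times_{\PP^1}E$ is \'etale over $X$ and is a ramified double cover of $E$. So it suffices to treat a ramified double cover $X\to E$ of an elliptic curve. Take a branch point as the origin, and fix a map $E\to\PP^1$ of degree two.

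Let $C\to\PP^1$ be the fibre product of two supersingular elliptic double covers with different branch loci. Its ramification indices are at most two, and $J_C$ contains a supersingular surface. Choose $\F_q$ over which $E$ and all its points above the branch locus of $C$ are rational.

Pull back $X\to E$ along the \'etale isogeny $1-\pi$, where $\pi$ is the $q$-Frobenius. We obtain an \'etale cover $X_1$ of $X$, with a double cover $X_1\to E$ ramified at every point of $E(\F_q)$. So $X_1\to\PP^1$ has even ramification indices above the branch locus of $C$. By Abhyankar's lemma, $X_1\times_{\PP^1}C$ is \'etale over $X_1$. It dominates $C$, as required.

\subsection{Genus two in characteristic two}
Write $X$ as $y^2+y=f(x)$, where the pole orders of $f$ are $(5)$, $(3,1)$ or $(1,1,1)$. In the first case $X$ has $2$-rank zero, and so is supersingular.

In the other cases, after a change of coordinate, $f=f_1+f_2$. Here $f_1$ is a cubic polynomial in type $(3,1)$ and is $ax+a'/x$ in type $(1,1,1)$. The function $f_2$ has one simple pole, at a point where $f_1$ is regular. The curve $E:w^2+w=f_1$ is elliptic, with invariant differential $\omega=dx$ or $\omega=dx/x$ respectively. The curve $X\times_{\PP^1}E$ is \'etale over $X$, and is the cover $z^2+z=f_2$ of $E$. Take a pole of $f_2$ as the origin of $E$, and let $c\neq0$ be the residue of $f_2\omega$ there.

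Pull back along $1-\pi$, which preserves $\omega$. We obtain an \'etale cover $X_1$ of $X$, given by $z^2+z=f_3$ over $E$, where $f_3\omega$ has a simple pole with residue $c$ at every point of $E(\F_q)$. Suppose that $h\in k(E)$ has only simple poles, and that $\res(h\omega)=c$ at each of them. For suitable $q$, the difference $h-f_3$ is regular at these poles. Hence the equation $v^2+v=h$ defines an \'etale cover $X_2$ of $X_1$.

In type $(3,1)$, take $h=\sum_{j=1}^3c/(x-b_j)$ with distinct $b_j\in k$. Then $X_2$ dominates a curve of type $(1,1,1)$, so it remains to treat that type.

In type $(1,1,1)$, put $t:=x^5$, so that $dt/t=\omega$, and take $h=c/(t-1)$. On $X_2$ we have $t=1+c/(v^2+v)$. The map $v\mapsto t$ is unramified at the four points above $t=0$ and $t=\infty$, while the zeros and poles of $t$ on $X_2$ have orders divisible by $5$. So $v:X_2\to\PP^1$ has ramification indices divisible by $5$ above these four points.

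The Fermat quintic is a cover of $\PP^1$ with three branch points and ramification indices $5$. In characteristic two it is a Hermitian curve, and so is supersingular, of genus six. By Abhyankar's lemma, an \'etale cover of $X_2$ dominates it. This completes the proof of Theorem \ref{t:examples}. \qed

\end{document}
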